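\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{ProA}{Proposition}[section]
\newtheorem*{TheA}{Theorem A}
\newtheorem*{TheB}{Theorem B}
\newtheorem*{TheC}{Theorem C}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Zl}{\overline{\mathbb{Z}}_{\ell}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Fl}{\overline{\mathbb{F}}_{\ell}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Br}{\mathrm{Br}}

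\title{On the $\ell$-blocks of $p$-adic groups in arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any reductive group over a finite extension of $\mathbb{Q}_p$ and let $\ell\neq p$. We determine the $\ell$-blocks of $G$, in all depths, from its complex characters. Two Bernstein components lie in the same $\ell$-block if and only if they are joined by a chain of characters of Levi subgroups that fail to be orthogonal on the $\ell$-regular elliptic elements. We then obtain explicit block decompositions for general $G$ when $q\equiv 1 \bmod \ell$ and $\ell$ is not small, and for classical groups at linear primes. We also prove an analogue of Brauer's second main theorem. No condition is imposed on $p$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a finite extension of $\mathbb{Q}_p$ with residue field of order $q$, and let $G=\mathbf{G}(k)$ for a connected reductive $k$-group $\mathbf{G}$. For a ring $R$ in which $p$ is invertible, $Rep_R(G)$ stands for the category of smooth $R[G]$-modules. Given a prime $\ell\neq p$, the \emph{$\ell$-blocks} of $G$ are the indecomposable direct factors of $Rep_{\Zl}(G)$.

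\bigskip

Bernstein \cite{Be} indexed the blocks of $Rep_\CC(G)$ by the set $\BB(G)$ of inertial classes $[M,\sigma]$ of cuspidal pairs, which we call \emph{components}. Once $\Ql$ is identified with $\CC$, an $\ell$-block is a finite set of components, and the problem is to say which components go together. For $GL_n$ and its inner forms the answer is given by the supercuspidal support modulo $\ell$ (Vign\'eras \cite{V2}, Helm \cite{He}, S\'echerre--Stevens \cite{SS}). For other groups that support need not be unique.

\bigskip

Lanard \cite{L1,L2} got around this obstacle in depth zero by means of systems of idempotents on the building. His factors are unions of $\ell$-blocks. He later found the unipotent $\ell$-blocks of simply connected groups, for most $\ell$ \cite{L3}. For classical groups with $p$ odd, Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} describe the blocks by a graph built from types. Dat and Fintzen \cite{DF} reduce the problem to depth zero when $\mathbf G$ is tame and $p$ is prime to the order of the Weyl group. These results rest on explicit constructions of representations. As far as we know, the $\ell$-blocks of an arbitrary $G$ have been determined only for banal $\ell$, where each of them is a single component \cite{DHKM2}.

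\bigskip

We give a description valid for every $G$, every $p$, every $\ell\neq p$ and every depth. Let $G_c$ be the union of the compact subgroups of $G$. An element of $G_c$ is \emph{$\ell$-regular} if the closed subgroup it generates has pro-order prime to $\ell$, and $G_{\ell'}$ is the set of these elements. Write $\Theta_\pi$ for the Harish-Chandra character of a complex representation $\pi$ of finite length. If $\pi,\pi'$ are two such representations of a Levi subgroup $M$, put
\[
\langle \pi,\pi'\rangle_{\ell'}=\sum_{T}\frac{1}{|N_M(T)/T|}\int_{T_{\ell'}}|D_M(\gamma)|\,\Theta_\pi(\gamma)\,\overline{\Theta_{\pi'}(\gamma)}\,d\gamma .
\]
Here $T$ runs over the conjugacy classes of elliptic maximal tori of $M$, $D_M$ is the Weyl discriminant, and the measures are the usual ones (section \ref{secForm}). We say that an irreducible representation of $M$ lies \emph{over} $S\subseteq\BB(G)$ if its cuspidal support defines an element of $S$.

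\begin{TheA}
For a subset $S$ of $\BB(G)$, the following are equivalent.
\begin{enumerate}
\item $S$ is a union of $\ell$-blocks.
\item Truncation: for every irreducible representation $\pi$ of $G$ over $S$, the function $\mathbf 1_{G_{\ell'}}\Theta_\pi$ agrees on $G_c$ with a linear combination of irreducible characters over $S$.
\item Independence: if a linear combination of irreducible characters of $G$ vanishes on $G_{\ell'}$, then so does the sum of its terms over $S$.
\item Orthogonality: for every Levi subgroup $M$, including $G$, and all irreducible representations $\pi,\pi'$ of $M$ with $\pi$ over $S$ and $\pi'$ not over $S$, we have $\langle\pi,\pi'\rangle_{\ell'}=0$.
\end{enumerate}
\end{TheA}

Thus the $\ell$-blocks are the connected components of the graph on $\BB(G)$ whose edges are given by the non-zero numbers $\langle\pi,\pi'\rangle_{\ell'}$. In particular they do not depend on the identification $\Ql\simeq\CC$. They are also the blocks over $\Fl$ (appendix \ref{secLift}). We prove Theorem A for any set of primes not containing $p$ (Theorem \ref{theMain}). For the set of all primes other than $p$, it says that the blocks over $\overline{\ZZ}[1/p]$ are determined by the values of characters on topologically unipotent elements.

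Condition (4) can often be decided from the torsion of the elliptic tori, without computing a character. This gives the following decompositions.

\begin{TheB}
\leavevmode
\begin{enumerate}
\item Let $\mathbf G$ be arbitrary. Suppose that $q\equiv1 \bmod \ell$, and that $\ell$ divides neither the order of the absolute Weyl group nor the order of the image of $\mathrm{Gal}(\bar k/k)$ in $\mathrm{Out}(\mathbf G_{\bar k})$. Then the $\ell$-block of $[M,\sigma]$ consists of the $[M,\chi\sigma]$, where $\chi$ is a character of $M$ of $\ell$-power order.
\item Let $\mathbf G$ be symplectic, odd special orthogonal or unitary. Suppose that $\ell$ and the order of $q$ modulo $\ell$ are odd. Then two components lie in the same $\ell$-block if and only if they have the same cuspidal representation on the classical factor and, up to duality, the same inertial supercuspidal support modulo $\ell$ on the general linear factors.
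\end{enumerate}
\end{TheB}

Our last result compares the $\ell$-blocks of $G$ with those of centralizers. For finite groups, its first part is Brauer's second main theorem.

\begin{TheC}
Suppose that $\ell\nmid|\pi_1(\mathbf G_{\mathrm{der}})|$. For each $t\in G$ of $\ell$-power order, with centralizer $H$, there is a map $b\mapsto b^G$ with finite fibres from the $\ell$-blocks of $H$ to those of $G$, with the following properties.
\begin{enumerate}
\item If $\pi$ is irreducible and lies over the $\ell$-block $B$, then
\[\Theta_\pi(ty)=\sum_{b^G=B}\Theta_{\pi,b}(y)\qquad(y\in H_{\ell'}),\]
where $\Theta_{\pi,b}$ is the restriction to $H_{\ell'}$ of a linear combination of irreducible characters over $b$. For each $b$, some $\Theta_{\pi,b}$ is non-zero.
\item Join the components of $\pi$ and $\pi'$ whenever $\Theta_{\pi,b}$ and $\Theta_{\pi',b}$ are both non-zero for some $t\neq1$ and some $b$. The connected components of this graph are the $\ell$-blocks of $G$.
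\end{enumerate}
\end{TheC}

For finite groups, Theorem A is due to Brauer and Osima (\cite{Os}, \cite[ch.~3]{Na}). Their proofs use the regular character and lift idempotents in algebras of finite rank. Neither tool is available here, and we use two substitutes.

The first is that the orbital integrals of an integral idempotent vanish outside $G_{\ell'}$, together with a version of this fact twisted by an element of $\ell$-power order. The proof takes $\ell^n$-th powers, an idea that goes back to Brauer and that Cliff \cite{Cl} used for infinite group rings. The second is the integrality of a weighted sum of orbital integrals at torsion elements. It rests on the computation of $K_0$ of the complex Hecke algebra by Bartels and L\"uck \cite{BL}, and the weights are modelled on the Euler--Poincar\'e measures of \cite{Ko}. We also use Dat's theorem that Bernstein's projectors are supported on $G_c$ \cite{D03}. Brauer characters of $p$-adic groups appear in \cite{D12}, and the Brauer homomorphism behind Theorem C is the one of Treumann--Venkatesh \cite{TV} and Feng \cite{Fe}.

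\bigskip

We do not obtain a closed list of the $\ell$-blocks for every pair $(G,\ell)$. Outside the cases of Theorem B, applying Theorem A requires information on characters. The case of $Sp_{2n}$ in \cite{L3} shows that the answer changes shape when $q$ has even order modulo $\ell$. We assume that $k$ has characteristic zero in order to use Harish-Chandra's harmonic analysis.

\bigskip

There are five sections. Section 1 collects facts on central idempotents and compact elements. Section 2 shows that integral idempotents respect the partition of $G_c$ by $\ell$-parts, and section 3 proves the converse. Section 4 translates this into Theorem A. Theorems B and C are proved in section 5.

\tableofcontents

\section*{Notation}

We write $BT$ for the extended Bruhat--Tits building of $G$, a complete CAT(0) space. For $x\in BT$, the stabilizer $G_x$ is compact and open, and $G_x^+$ is the pro-$p$-radical of its parahoric subgroup. Every compact subgroup lies in some $G_x$, and the $G_x$ form finitely many conjugacy classes. An exponent $t$ denotes the fixed points of $t$, acting by conjugation in the case of groups. The split component of a Levi subgroup $M$ is $A_M$, and $M^1$ is the common kernel of its unramified characters.

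The letters $K,K'$ always denote open pro-$p$-subgroups, and $e_K$ is the Haar probability measure of $K$. For a $\ZZ[1/p]$-algebra $R$, the Hecke algebra $\HH_R=\HH_R(G)$ consists of the locally constant, compactly supported $R$-valued measures. It is spanned by the $ge_K$.

On $G$, and on the centralizer $G^\gamma$ of a semisimple element, we use Haar measures $\mu$ and $\mu_\gamma$ that give open pro-$p$-subgroups a volume in $p^\ZZ$. For $f=F\mu\in\HH_R$ put
\[\tau(f)=F(1),\qquad O_\gamma(f)=\int_{G/G^\gamma}F(g\gamma g^{-1})\,\frac{d\mu}{d\mu_\gamma}.\]
These are traces on $\HH_R$. They take values in $R$, because the $K$-orbits in $G/G^\gamma$ have volume in $p^\ZZ$.

For each $\ell\neq p$ we fix an isomorphism $\Ql\simeq\CC$. Finally, $\Pi$ is a set of primes not containing $p$, and $R_\Pi\subset\CC$ is obtained from the ring of algebraic integers by inverting all primes outside $\Pi$. Thus $R_\Pi\subset\Zl$ for $\ell\in\Pi$.

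\section{Central idempotents and compact elements}

This section phrases the problem in terms of Bernstein's projectors and recalls what we need about the cocentre of the Hecke algebra.

\subsection{Blocks}

Let $R$ be a subring of $\CC$ containing $1/p$. The centre $\mathfrak Z_R(G)$ of $Rep_R(G)$ is the ring of bimodule endomorphisms of $\HH_R$. It is therefore the subring of $\mathfrak Z_\CC(G)$ that preserves $\HH_R$. By \cite{Be}, the idempotents of $\mathfrak Z_\CC(G)$ are the $e_S=\sum_{\fs\in S}e_\fs$ for $S\subseteq\BB(G)$, and a given $f\in\HH_\CC$ is killed by almost all $e_\fs$.

\begin{Def}
The set $S$ is \emph{$R$-closed} if $e_S\HH_R\subseteq\HH_R$, or equivalently if $\tau(e_Sf)\in R$ for all $f\in\HH_R$. An \emph{$R$-block} is a minimal non-empty $R$-closed set.
\end{Def}

Complements and arbitrary intersections of $R$-closed sets are $R$-closed. Hence the $R$-blocks $B$ partition $\BB(G)$, and $Rep_R(G)$ is the product of the indecomposable categories $e_BRep_R(G)$. The decomposition by depth holds over $\ZZ[1/p]$ \cite[appendix]{D09}, so every $R$-block is finite.

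For a Levi subgroup $M$, let $S_M$ be the preimage of $S$ under $\BB(M)\to\BB(G)$.

\begin{Lem}\label{lemLevi}
If $S$ is $R$-closed, then so is $S_M$.
\end{Lem}

\begin{proof}
Let $P=MN$ be parabolic and let $K_M$ be the image of $K\cap P$ in $M$. The idempotent $e_S$ acts on $R[G/K]$, hence on its module of $N$-coinvariants $R[N\backslash G/K]$. On $\CC[N\backslash G/K]$ this is the action of $e_{S_M}$. Therefore $e_{S_M}$ preserves $R[N\backslash G/K]\cap\CC[M/K_M]=R[M/K_M]$. The groups $K_M$ are arbitrarily small.
\end{proof}

\subsection{Sections}

A \emph{$\Pi$-element} is an element of finite order whose order has all its prime factors in $\Pi$. If $g\in G_c$, the closure of $\langle g\rangle$ is procyclic and has an open pro-$p$-subgroup. In that group $g$ factors uniquely as $g_\Pi g_{\Pi'}$, where $g_\Pi$ is a $\Pi$-element and $g_{\Pi'}$ has pro-order prime to $\Pi$. The \emph{section} of a $\Pi$-element $t$ is
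\[G[t]=\{g\in G_c : g_\Pi\text{ is conjugate to }t\},\]
and we put $G_{\Pi'}=G[1]$.

We will often use two consequences of the Schur--Zassenhaus theorem. Let $t$ be a $\Pi$-element normalizing $K$.
\begin{itemize}
\item[(SZ1)] Every $\Pi$-element of $tK$ is $K$-conjugate to $t$.
\item[(SZ2)] Every coset $gK$ that is stable under conjugation by $t$ meets $G^t$.
\end{itemize}
If $g\in G_c$ normalizes $K$, then (SZ1) gives $gK\subseteq G[g_\Pi]$. So sections are open. Applying (SZ1) to $G_x^+\subseteq G_x$ shows that there are finitely many of them.

\begin{Lem}\label{lemHyp}
Let $t$ have finite order and let $h\in G^t\setminus G_c$. There is a $K$ such that, for all $m\geq1$, neither $(hK)^m$ nor $t(hK)^m$ meets $G_c$.
\end{Lem}

\begin{proof}
The element $h$ is a hyperbolic isometry of $BT$. It preserves the non-empty closed convex set $BT^t$, so it has an axis there \cite[II.6]{BH}. Take $x$ on this axis, and take $K$ fixing $x$ and $h^{-1}x$. Every $g\in hK\cup thK$ satisfies $gx=hx$ and $g^{-1}x=h^{-1}x$.

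Given a sequence $(g_i)$ of such elements, put $x_i=g_1\cdots g_ix$. Then
\[(x_{i-1},x_i,x_{i+1})=g_1\cdots g_i\,(h^{-1}x,x,hx).\]
The path through the $x_i$ is thus a local geodesic, hence a geodesic, and $x_i$ tends to infinity. It follows that the powers of any element of $(hK)^m$ or $t(hK)^m$ are unbounded.
\end{proof}

In particular $G_c$ is closed, and so is each section.

\subsection{The cocentre}

Let $\Hb=\HH_\CC/[\HH_\CC,\HH_\CC]$, which is also the space of coinvariants of $\HH_\CC$ under conjugation. For an open and closed invariant set $X\subseteq G$, let $\Hb(X)$ be the image of the measures supported in $X$. Then
\[\Hb=\Hb(G_c)\oplus\Hb(G\setminus G_c),\qquad \Hb(G_c)=\bigoplus_t\Hb(G[t]),\]
where $t$ runs over the conjugacy classes of $\Pi$-elements. We write $d_\Pi$ for multiplication by the characteristic function of $G_{\Pi'}$. We will use the following known results.

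\begin{The}\label{theKnown}
\leavevmode
\begin{enumerate}
\item \textup{(\cite{HC}, \cite{Ka})} An element of $\Hb$ is zero if it is killed by $O_\gamma$ for a dense set of strongly regular $\gamma$, or if it is killed by all irreducible characters.
\item \textup{(\cite{D03}; see also \cite{BKB})} If $f$ is supported outside $G_c$, then $\tau(e_\fs f)=0$ for all $\fs\in\BB(G)$.
\item \textup{(\cite{BL})} The group $K_0(\HH_\CC(G))$ is generated by the images of the groups $K_0(\HH_\CC(J))$, where $J$ is a compact open subgroup.
\end{enumerate}
\end{The}

Applying the Hattori--Stallings trace to (3), we see that \emph{the class in $\Hb$ of any idempotent of $\HH_\CC$ is a $\ZZ$-linear combination of classes of idempotents supported in groups $G_x$}. In particular it lies in $\Hb(G_c)$.

Let $g\in G_c$ normalize $K$, and write $t=g_\Pi$ and $y=g_{\Pi'}$. For each character $\chi$ of the finite cyclic group $Y=\langle y\rangle K/K$, put
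\[\epsilon_\chi=|Y|^{-1}\sum_{u\in Y}\chi(u)^{-1}ue_K.\]
This is an idempotent of $\HH_{R_\Pi}$. It commutes with $t$ and is supported in $G_{\Pi'}$. Moreover
\begin{equation}\label{eqSpan}
tye_K=\sum_\chi\chi(y)\,t\epsilon_\chi .
\end{equation}

\begin{Lem}\label{lemSpan}
Every $f\in\HH_R$ supported in $G[t]$ is an $R$-linear combination of conjugates of elements $tye_K$ as above. The space $\Hb(G_c)$ is stable under every $e_S$.
\end{Lem}

\begin{proof}
By cutting the support into finitely many pieces, we may assume that it lies in a compact open subgroup $J$. Then $f$ is a combination of elements $ge_K$ with $g\in J\cap G[t]$ and $K$ normal in $J$. This gives the first claim. With $\Pi=\emptyset$, formula \eqref{eqSpan} now shows that $\Hb(G_c)$ is exactly the span of the classes of idempotents. That span is stable under $e_S$.
\end{proof}

\section{Orbital integrals of integral idempotents}

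In this section $\Pi=\{\ell\}$ and $\Lambda=\Zl$, with its $\ell$-adic absolute value. We show that an idempotent of $\mathfrak Z_\Lambda(G)$ preserves each $\Hb(G[t])$.

\subsection{A lemma on traces}

Let $A$ be a $\Lambda$-algebra, possibly without unit, and let $\phi:A\to\Lambda$ be a linear map with $\phi(ab)=\phi(ba)$. Call $a\in A$ \emph{negligible} if $\phi(a^{\ell^n})\to0$ as $n\to\infty$.

\begin{Lem}\label{lemTrace}
If $A$ is spanned by negligible elements, then every element of $A$ is negligible. In particular $\phi$ vanishes on idempotents.
\end{Lem}

\begin{proof}
Put $c=\sup_{a\in A}\limsup_n|\phi(a^{\ell^n})|$, so that $c\leq1$. Write $a=a_1+\dots+a_m$ with each $a_i$ negligible. Expand $a^{\ell^n}$ and group the words into orbits under rotation. This gives
\[\phi(a^{\ell^n})=\sum_i\phi(a_i^{\ell^n})+\sum_{j=1}^n\ell^j\sum_{w\in W_j}\phi(w^{\ell^{n-j}}),\]
where $W_j$ represents the aperiodic words of length $\ell^j$ up to rotation. The set $W_j$ is finite and independent of $n$.

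Fix $r\geq 1$. The terms with $j>r$ are bounded by $|\ell|^r$. Each of the finitely many terms with $1\leq j\leq r$ has upper limit at most $|\ell|c$. Hence $c\leq\max(|\ell|c,|\ell|^r)$ for every $r$, and so $c=0$.
\end{proof}

\subsection{Idempotents commuting with an $\ell$-element}

Fix an $\ell$-element $t$, possibly $t=1$, and put $H=G^t$. We apply the lemma to the algebra $\HH_\Lambda^t$.

\begin{Lem}\label{lemTypes}
The $\Lambda$-module $\HH_\Lambda^t$ is spanned by elements of the following three types, where $K$ is normalized by $t$.
\begin{enumerate}
\item[(i)] $he_K$, where $h\in H\cap G_c$ normalizes $K$.
\item[(ii)] $he_K$, where $h\in H$, and neither $(hK)^m$ nor $t(hK)^m$ meets $G_c$ for any $m\geq1$.
\item[(iii)] The sum of the distinct $\langle t\rangle$-conjugates of an element $ge_K$ not fixed by $t$.
\end{enumerate}
If $a$ has type \textup{(iii)}, then $O_\gamma(ta^{\ell^n})\in\ell^n\Lambda$ for every semisimple $\gamma$.
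\end{Lem}

\begin{proof}
Attach to each $h\in H$ an open neighbourhood $U_h$ in $G$. If $h\in G_c$, let $U_h$ be a compact open subgroup containing $t$ and $h$. Otherwise let it be the coset given by Lemma \ref{lemHyp}.

Let $f\in\HH_\Lambda^t$. By compactness there is a $K$, normalized by $t$, such that $fe_K=f$ and such that each coset $hK$ with $h\in H\cap\operatorname{supp}f$ lies in some $U_{h'}$. By (SZ2), $f$ is a combination of elements of type (iii) and of these $he_K$. If $h'\notin G_c$, then $he_K$ has type (ii). If $h'\in G_c$, choose $K'\subseteq K$ normal in $U_{h'}$. Splitting $hK$ into cosets of $K'$ expresses $he_K$ through elements of types (i) and (iii).

Now let $a=\sum_{i\in\ZZ/\ell^r}b_i$, with $r\geq1$ and $tb_it^{-1}=b_{i+1}$, and put $m=\ell^n$. We have
\[O_\gamma(t\,b_{i_1}b_{i_2}\cdots b_{i_m})=O_\gamma(t\,b_{i_2}\cdots b_{i_m}b_{i_1+1}).\]
The permutation $(i_1,\dots,i_m)\mapsto(i_2,\dots,i_m,i_1+1)$ has $\ell$-power order. Its $m$-th power adds $1$ to every index, so it has no fixed point. All orbits therefore have length divisible by $m$.
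\end{proof}

\begin{Pro}\label{proSection}
If $E\in\HH_\Lambda$ is an idempotent commuting with $t$, then the class of $tE$ lies in $\Hb(G[t])$.
\end{Pro}

\begin{proof}
Since $t$ has finite order, $tE$ is a linear combination of idempotents of $\HH_\CC$. So its class lies in $\Hb(G_c)$. By Theorem \ref{theKnown}(1), it remains to show that $O_\gamma(tE)=0$ for strongly regular $\gamma\in G_c\setminus G[t]$.

The map $\phi(a)=O_\gamma(ta)$ is a trace on $\HH_\Lambda^t$. We check that the generators of Lemma \ref{lemTypes} are negligible. In type (i), $ta^{\ell^n}=th^{\ell^n}e_K$. For large $n$ the element $h^{\ell^n}$ is $\ell$-regular, so this measure is supported in $G[t]$. In type (ii), $ta^{\ell^n}$ is supported outside $G_c$. Type (iii) was treated in the lemma. Lemma \ref{lemTrace} now gives $\phi(E)=0$.
\end{proof}

\begin{Cor}\label{corOrth}
If $S$ is $\Zl$-closed, then $e_S$ preserves $\Hb(G[t])$ for every $\ell$-element $t$.
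\end{Cor}

\begin{proof}
By Lemma \ref{lemSpan} and \eqref{eqSpan}, it is enough to apply the proposition to $E=e_S\epsilon_\chi$.
\end{proof}

\section{Construction of integral idempotents}

We return to a general set $\Pi$ and prove the converse of Corollary \ref{corOrth}. The number $\tau(E)$ attached to a complex idempotent $E$ need not lie in $R_\Pi$. We make it integral by adding orbital integrals at the non-trivial $\Pi$-elements.

\subsection{Weights on the building}

For $x\in BT$, consider the local homology group
\[\St_x=H_{\dim BT}(BT,BT\setminus\{x\};\ZZ).\]
It is a representation of $G_x/G_x^+$, and we write $\St_x(g)$ for its character. Let $c$ be a point of an open chamber whose closure contains $x$. By the Solomon--Tits theorem, $\St_x$ is free of rank one over $\ZZ[G_c^+/G_x^+]$, with basis the fundamental class of any apartment through $c$. In particular $\St_x(1)$ is a power of $p$.

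\begin{Lem}\label{lemWeight}
Let $t$ be a $\Pi$-element. The number $w_t=\St_x(t)\,\mu_t\big((G_x^+)^t\big)$ does not depend on $x\in BT^t$.
\end{Lem}

\begin{proof}
As $BT^t$ is connected, it suffices to compare $x$ with a nearby point $y\in BT^t$. Then $G_x^+\subseteq G_y^+\subseteq G_x$, and we put $U=G_y^+/G_x^+$. Restricting relative cycles from a small ball around $x$ gives a $(G_x\cap G_y)$-equivariant map $\St_x\to\St_y$. Describe both modules using a chamber whose closure contains $y$. We find that $\St_x$ is free over $\ZZ[U]$ and that $\St_y$ is its module of $U$-coinvariants.

After tensoring with $\ZZ_p$, the map has a $t$-equivariant section, since the order of $t$ is prime to $p$. The resulting map $\ZZ_p[U]\otimes\St_y\to\ZZ_p\otimes\St_x$ is surjective by Nakayama's lemma, and bijective by comparison of ranks. It is $t$-equivariant when $t$ acts on $U$ by conjugation. Hence $\St_x(t)=|U^t|\,\St_y(t)$. By (SZ2), $|U^t|=[(G_y^+)^t:(G_x^+)^t]$.
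\end{proof}

The trace $w_tO_t$ is independent of $\mu_t$ and depends only on the conjugacy class of $t$. Summing over the classes of $\Pi$-elements, we define
\[\tau_\Pi=\sum_t w_tO_t .\]
The term $t=1$ is $\tau$ multiplied by a power of $p$.

\subsection{Integrality}

\begin{Pro}\label{proIndex}
For every idempotent $E\in\HH_\CC$ we have $\tau_\Pi(E)\in R_\Pi$. If the class of $E$ lies in $\Hb(G_{\Pi'})$, then $\tau(E)\in R_\Pi$.
\end{Pro}

\begin{proof}
The second claim follows from the first, because $O_t$ kills $\Hb(G_{\Pi'})$ for $t\neq1$. For the first, Theorem \ref{theKnown}(3) allows us to assume that $E\in\CC[\Gamma]$, where $\Gamma=G_x/K$ and $K\subseteq G_x^+$ is normal in $G_x$. Let $\psi$ be the character of the dual of $\CC[\Gamma]E$. Then $E$ has the same class as the measure $\psi\mu/\mu(G_x)$ on $G_x$.

By (SZ1), the conjugacy classes of $\Pi$-elements of $G_x$ correspond bijectively to those of $\Gamma$. In the orbital integral at $t\in G_x$, the $G_x$-class of $t$ has volume $\mu(G_x)/\mu_t(G_x^t)$. By Lemma \ref{lemWeight}, all the weights can be computed at $x$. Summing over these classes and using (SZ2), we get
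\[\tau_\Pi(E)=\sum_{t}\frac{\St_x(t)\psi(t)}{[G_x^t:(G_x^+)^t]}
=\frac1{|\Gamma|}\sum_{t\in\Gamma,\ t^n=1}\St_x(t)\,\big|(G_x^+/K)^t\big|\,\psi(t),\]
where $n$ is the $\Pi$-part of $|\Gamma|$.

The function $t\mapsto|(G_x^+/K)^t|$ is a permutation character of $\Gamma$. So the last summand is a character of $\Gamma$. By a theorem of Frobenius \cite[\S11.2]{Se}, the sum of a character over the solutions of $t^n=1$ is $n$ times an algebraic integer when $n$ divides $|\Gamma|$. Finally, $|\Gamma|/n$ is invertible in $R_\Pi$.
\end{proof}

\begin{The}\label{theCocentre}
For $S\subseteq\BB(G)$, the following are equivalent.
\begin{enumerate}
\item[(a)] $S$ is $R_\Pi$-closed.
\item[(b)] $S$ is $\Zl$-closed for every $\ell\in\Pi$.
\item[(c)] $e_S$ commutes with $d_\Pi$ on $\Hb(G_c)$.
\end{enumerate}
When they hold, the distribution $e_S$ is supported in $G_{\Pi'}$.
\end{The}

\begin{proof}
Clearly (a) implies (b). On $\Hb(G_c)$ we have $d_\Pi=\prod_{\ell\in\Pi}d_\ell$, and almost all factors are the identity. So (b) implies (c) by Corollary \ref{corOrth}.

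Assume (c) and let $f\in\HH_{R_\Pi}$. We must show that $\tau(e_Sf)\in R_\Pi$, and we may split $f$ according to its support. If $f$ is supported outside $G_c$, then $\tau(e_Sf)=0$ by Theorem \ref{theKnown}(2). If $f$ is supported in $G_c\setminus G_{\Pi'}$, then the class of $e_Sf$ lies in $\Hb(G_c\setminus G_{\Pi'})$, so again $\tau(e_Sf)=0$. This proves the claim on the support.

If $f$ is supported in $G_{\Pi'}$, then by Lemma \ref{lemSpan} and \eqref{eqSpan} we may assume that $f=\epsilon_\chi$. Now $e_Sf$ is an idempotent whose class lies in $\Hb(G_{\Pi'})$, and Proposition \ref{proIndex} applies.
\end{proof}

\section{Blocks and characters}

We now dualize Theorem \ref{theCocentre}. The aim is to find a scalar product for which both $e_S$ and $d_\Pi$ are orthogonal projections.

\subsection{Characters on compact elements}

Let $\DD(G)$ be the span of the restrictions to $G_c$ of the irreducible characters, and let $\DD_S$ be the span of those over $S$. We regard the elements of $\DD(G)$ both as functions and as linear forms on $\Hb(G_c)$.

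By van Dijk's formula \cite{vD}, parabolic induction defines maps $i_M:\DD(M)\to\DD(G)$. The Grothendieck group of a component $\fs$ is spanned by finitely many families $i_M(\chi\sigma)$, with $\chi$ unramified \cite{BDK}. Each family has a single image in $\DD(G)$, so $\DD_\fs$ is finite-dimensional. By Theorem \ref{theKnown}(1), it is the dual of $e_\fs\Hb(G_c)$.

Thus $\DD(G)=\bigoplus_\fs\DD_\fs$ is the space of linear forms on $\Hb(G_c)$ that vanish on almost all the $e_\fs\Hb(G_c)$. Since $R_\Pi$-blocks are finite, Theorem \ref{theCocentre} shows that $d_\Pi$ preserves $\DD(G)$. It also shows that \emph{$S$ is $R_\Pi$-closed if and only if $e_S$ and $d_\Pi$ commute on $\DD(G)$}.

\subsection{Compatibility with parabolic restriction}

Let $P=MN$ be parabolic. Take a point $x$ of the building of $M$, embedded in $BT$, and a Moy--Prasad subgroup $K=G_{x,r}$ with $r>0$. Put $K_M=K\cap M$. Let $a\in A_M$ strictly contract $N$, and put $s=e_Kae_K$.

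Bernstein's stabilization theorem holds over $\ZZ[1/p]$ by \cite[\S4]{DHKM1}. It says that for every smooth $\ZZ[1/p][G]$-module $V$ there is an $n$ such that $V^K=\ker s^n\oplus\operatorname{im}s^n$ and $s$ is invertible on $\operatorname{im}s^n$. The summand $\operatorname{im}s^n$ then maps isomorphically onto $V_N^{K_M}$.

\begin{Pro}\label{proJacquet}
The Jacquet functor defines a map $r_M:\DD(G)\to\DD(M)$, and this map commutes with $d_\Pi$.
\end{Pro}

\begin{proof}
It is enough to prove the following, for each $\ell\neq p$ and each $\ell$-element $t\in M$: if a virtual character of $G$ vanishes on $G[t]$, then its Jacquet module vanishes on $M[t]$. The space $\Hb(M[t])$ is spanned by elements $tye_{K_M}$, where $ty\in M_x$ has $\ell$-part $t$, and $x$ and $K$ are as above.

Apply stabilization to $V=\ZZ[1/p][G/K]$, for which $V^K=e_K\HH_{\ZZ[1/p]}e_K$. The projection onto $\operatorname{im}s^n$ commutes with right multiplication, so it is left multiplication by an idempotent $\epsilon$. The elements $te_K$ and $ye_K$ commute with $s$, hence with $\epsilon$. For an admissible complex representation $\pi$, the operator $s$ is invertible on $\epsilon\pi^K$ and nilpotent on $(e_K-\epsilon)\pi^K$. So $\epsilon\pi^K\simeq\pi_N^{K_M}$, and \eqref{eqSpan} gives
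\[\Theta_{\pi_N}(tye_{K_M})=\Theta_\pi(ty\epsilon)=\sum_\chi\chi(y)\,\Theta_\pi(t\epsilon_\chi\epsilon).\]
By Proposition \ref{proSection}, the class of each $t\epsilon_\chi\epsilon$ lies in $\Hb(G[t])$. The normalization of the Jacquet functor plays no role on compact elements.
\end{proof}

\subsection{A scalar product}\label{secForm}

Fix a uniformizer of $k$, and let $L_M\subseteq A_M$ be the lattice obtained by evaluating the cocharacters of $A_M$ at it. On an elliptic maximal torus $T$ of $M$ we use the Haar measure for which $T/L_M$ has volume $1$. For $\Theta,\Theta'\in\DD(M)$ put
\[\langle\Theta,\Theta'\rangle=\sum_T\frac1{|N_M(T)/T|}\int_{T_c}|D_M(\gamma)|\,\Theta(\gamma)\overline{\Theta'(\gamma)}\,d\gamma,
\qquad \langle\pi,\pi'\rangle_{\Pi'}=\langle d_\Pi\Theta_\pi,\Theta_{\pi'}\rangle .\]
For $\Pi=\{\ell\}$, this is the pairing of the introduction.

\begin{Lem}\label{lemEll}
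Distinct components of $M$ are orthogonal for $\langle\ ,\ \rangle$. If $\langle\Theta,\Theta\rangle=0$, then $\Theta$ is a sum of elements induced from proper Levi subgroups of $M$.
\end{Lem}

\begin{proof}
For virtual representations of $M/L_M$, with the integrals taken over $T/L_M$, these are results of Kazhdan \cite{Ka} and Arthur \cite[\S6]{Ar}. We reduce to that case. Unramified twists change neither the component of an irreducible representation nor its character on $M_c$. So we may twist it to make it trivial on $L_M$, and then average over the twists by the characters of the finite group $M/M^1L_M$. The resulting virtual character is supported in $M^1L_M$. Since $T\cap M^1L_M=T_c\times L_M$, the integral over $T/L_M$ becomes the integral over $T_c$.
\end{proof}

For $\Theta,\Theta'\in\DD(G)$ we now put
\[(\Theta,\Theta')=\sum_M\langle r_M\Theta,r_M\Theta'\rangle,\]
where $M$ runs over the standard Levi subgroups, including $G$.

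\begin{Pro}\label{proForm}
This hermitian form is positive definite, and $e_S$ and $d_\Pi$ are orthogonal projections for it.
\end{Pro}

\begin{proof}
The operator $e_S$ is self-adjoint by Lemma \ref{lemEll}, and $d_\Pi$ is self-adjoint by Proposition \ref{proJacquet}. Suppose that $(\Theta,\Theta)=0$. By induction on the rank and transitivity of the Jacquet functors, $r_M\Theta=0$ for all $M\neq G$. By Lemma \ref{lemEll}, $\Theta$ is a sum of properly induced elements. By \cite[\S5]{BDK}, there are constants $c_M$ such that $1+\sum_{M\neq G}c_Mi_Mr_M$ kills all properly induced representations. Applying this operator to $\Theta$ gives $\Theta=0$.
\end{proof}

\subsection{The block criterion}

The next theorem, with $\Pi=\{\ell\}$, is Theorem A.

\begin{The}\label{theMain}
For $S\subseteq\BB(G)$, the following are equivalent.
\begin{enumerate}
\item $S$ is $R_\Pi$-closed, that is, a union of $\ell$-blocks for every $\ell\in\Pi$.
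\item $d_\Pi\DD_S\subseteq\DD_S$.
\item The kernel of $d_\Pi$ on $\DD(G)$ is stable under $e_S$.
\item $\langle\pi,\pi'\rangle_{\Pi'}=0$ whenever $\pi,\pi'$ are irreducible representations of a Levi subgroup, with $\pi$ over $S$ and $\pi'$ not over $S$.
\end{enumerate}
\end{The}

\begin{proof}
Condition (1) says that $e_S$ and $d_\Pi$ commute on $\DD(G)$. Two orthogonal projections commute if and only if one preserves the image, or the kernel, of the other. So (1), (2) and (3) are equivalent by Proposition \ref{proForm}.

Assume (1), and let $\pi,\pi'$ be representations of $M$ as in (4). By Lemma \ref{lemLevi} and condition (2) for $M$, we have $d_\Pi\Theta_\pi\in\DD_{S_M}$. Lemma \ref{lemEll} gives (4).

Conversely, assume (4). Let $\Theta\in\DD_S$ and $\Theta'\in\DD_{\BB(G)\setminus S}$. By Proposition \ref{proJacquet},
\[(d_\Pi\Theta,\Theta')=\sum_M\langle d_\Pi r_M\Theta,r_M\Theta'\rangle=0 .\]
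Hence $d_\Pi\Theta\in\DD_S$, which is (2).
\end{proof}

As the spaces $\DD_\fs$ are finite-dimensional, finitely many integrals decide whether two given components are joined by an edge. If $G$ has no element of order $\ell$, then $d_\ell=1$, and we recover the banal decomposition of \cite{DHKM2}.

\section{Properties of the $\ell$-blocks}

From now on $\Pi=\{\ell\}$ and $\Lambda=\Zl$. We first compute the graph of Theorem A in two cases. We then turn to centralizers and to Langlands parameters.

\subsection{The case $q\equiv1 \bmod \ell$}

Let $n_G$ be the product of the order of the absolute Weyl group and the order of the image of $\mathrm{Gal}(\bar k/k)$ in $\mathrm{Out}(\mathbf G_{\bar k})$.

\begin{Lem}\label{lemTheta}
Suppose that $\ell\mid q-1$ and $\ell\nmid n_G$. Every Levi subgroup $M$ has a continuous homomorphism $\theta$ to a finite abelian $\ell$-group $Z$ such that $T_{\ell'}=T_c\cap\ker\theta$ for every elliptic maximal torus $T$ of $M$.
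\end{Lem}

\begin{proof}
Let $\boldsymbol\mu$ be the group of roots of unity of $\ell$-power order in $k$. The Galois group and the absolute Weyl group of $\mathbf M$ generate a subgroup $\Delta$ of $\mathrm{Aut}(X^*(\mathbf T))$ whose order divides $n_G$. So the splitting field of $\mathbf T$ has degree prime to $\ell$. Since $k$ contains the $\ell$-th roots of unity, that field has no further roots of unity of $\ell$-power order. The $\ell$-primary torsion of $T$ is therefore
\[(X_*(\mathbf T)\otimes\boldsymbol\mu)^{\mathrm{Gal}}=X_*(\mathbf T)^{\mathrm{Gal}}\otimes\boldsymbol\mu=\mathrm{Hom}(X^*(A_M),\boldsymbol\mu).\]

Let $X$ be the group of $k$-rational characters of $\mathbf M$. Given a character of $A_M$, extend it to $\mathbf T$ and sum over $\Delta$. The result lies in $X$ and restricts to $|\Delta|$ times the given character. So $X$ has index prime to $\ell$ in $X^*(A_M)$.

A continuous retraction $k^\times\to\boldsymbol\mu$ now defines $\theta:M\to Z=\mathrm{Hom}(X,\boldsymbol\mu)$, and $\theta$ is injective on the $\ell$-primary torsion of $T$. For $\gamma\in T_c$ we have $\theta(\gamma)=\theta(\gamma_\ell)$, which proves the lemma.
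\end{proof}

\begin{The}
Suppose that $\ell\mid q-1$ and $\ell\nmid n_G$. The $\ell$-block of $[L,\sigma]$ is the set of the $[L,\chi\sigma]$, where $\chi$ runs over the smooth characters of $L$ of $\ell$-power order.
\end{The}

\begin{proof}
Call this set $S$. For irreducible representations $\pi,\pi'$ of a Levi subgroup $M$, Lemma \ref{lemTheta} gives
\[\langle\pi,\pi'\rangle_{\ell'}=\frac1{|Z|}\sum_{\eta\in\widehat Z}\big\langle(\eta\circ\theta)\,\Theta_\pi,\Theta_{\pi'}\big\rangle .\]
If $\pi$ lies over $S$, then so does each twist $(\eta\circ\theta)\pi$. By Lemma \ref{lemEll}, $S$ satisfies condition (4), so it is a union of $\ell$-blocks.

By van Dijk's formula, the characters of $i_L\sigma$ and $i_L(\chi\sigma)$ agree on $G_{\ell'}$. They do not vanish there, because $G_{\ell'}$ is a neighbourhood of $1$. By condition (3), no union of $\ell$-blocks separates $[L,\sigma]$ from $[L,\chi\sigma]$.
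\end{proof}

\subsection{Classical groups at linear primes}

Let $G$ be a symplectic or odd special orthogonal group, and put $k'=k$; or let $G$ be a unitary group for a quadratic extension $k'/k$. We allow $p=2$. We say that $\ell$ is \emph{linear} if $\ell$ is odd and the order of $q$ modulo $\ell$ is odd. For a unitary group with $k'/k$ unramified, we also allow this order to be a multiple of $4$.

The Levi subgroups have the form
\[M=GL_{n_1}(k')\times\dots\times GL_{n_r}(k')\times G_0,\]
with $G_0$ of the same type as $G$. Write $\rho^*$ for the contragredient of $\rho$, composed with the Galois involution in the unitary case. A component of $G$ is given by a cuspidal representation $\sigma_0$ of some $G_0$ and an unordered family of cuspidal representations $\rho_i$ of the $GL_{n_i}(k')$. Each $\rho_i$ is taken up to unramified twist and up to $*$.

We may twist $\rho_i$ so that it is integral. Its reduction modulo $\ell$ is then irreducible, and its supercuspidal support consists of $m_i$ unramified twists of a single supercuspidal representation $\varrho_i$ \cite[ch.~III]{V1}. We attach to the component the formal sum $\mathfrak a=\sum_im_i[\varrho_i]$, where the brackets denote the class up to unramified twist and up to $*$.

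\begin{The}
If $\ell$ is linear, two components of $G$ lie in the same $\ell$-block if and only if they have the same pair $(\sigma_0,\mathfrak a)$.
\end{The}

\begin{proof}
An elliptic maximal torus of $G_0$ is a product of norm-one groups of quadratic field extensions $E/E_0$, with $E=E_0\otimes_kk'$ in the unitary case. Suppose that one of these groups contains an element of order $\ell$. The Galois involution inverts this element, so $E/E_0$ is unramified and $q^f\equiv-1\bmod\ell$, where $f$ is the residual degree of $E_0/k$. For a unitary group with $k'/k$ unramified, $f$ is odd. In every case this contradicts the linearity of $\ell$. So on $G_0$ the pairing $\langle\ ,\ \rangle_{\ell'}$ equals $\langle\ ,\ \rangle$.

The pairing $\langle\ ,\ \rangle_{\ell'}$ on $M$ is the product of the pairings on the factors. Suppose that $\langle\pi,\pi'\rangle_{\ell'}\neq0$. By Lemma \ref{lemEll}, the $G_0$-factors of $\pi$ and $\pi'$ lie in one component. By Theorem A, their $GL_{n_i}$-factors lie in one $\ell$-block. By \cite{He}, the $\ell$-blocks of a general linear group are the fibres of the inertial supercuspidal support modulo $\ell$. Hence $(\sigma_0,\mathfrak a)$ is constant along the edges of the graph, and so on $\ell$-blocks.

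Conversely, take two components with the same $(\sigma_0,\mathfrak a)$. Choose a representative in each $*$-orbit of supercuspidal inertial classes modulo $\ell$. After replacing some $\rho_i$ by $\rho_i^*$, we may assume that every $\varrho_i$ lies in a chosen class. Our two components then come from components $\mathfrak t\times[\sigma_0]$ and $\mathfrak t'\times[\sigma_0]$ of a Levi subgroup $GL_m(k')\times G_0$, where $\mathfrak t$ and $\mathfrak t'$ have the same inertial supercuspidal support modulo $\ell$. By \cite{He} and Theorem A, a path joins $\mathfrak t$ to $\mathfrak t'$ in the graph of $GL_m(k')$. Since $\langle\sigma_0,\sigma_0\rangle_{\ell'}=\langle\Theta_{\sigma_0},\Theta_{\sigma_0}\rangle\neq0$, tensoring with $\sigma_0$ turns it into a path in the graph of $G$.
\end{proof}

This completes the proof of Theorem B.

\subsection{Compatibility with centralizers}

Assume that $\ell\nmid|\pi_1(\mathbf G_{\mathrm{der}})|$, and let $t$ be an $\ell$-element. The centralizer of $t$ in $\mathbf G$ is connected \cite{St}, so everything above applies to $H=G^t$. We begin by comparing the two cocentres.

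\begin{Lem}\label{lemDescent}
There is an isomorphism $j_t:\Hb(H_{\ell'})\to\Hb(G[t])$ that sends $ue_{K^t}$ to $tue_K$ whenever $u\in H_{\ell'}$ and $K$ is normalized by $t$ and $u$. For $y\in H_{\ell'}$ with $ty$ strongly regular, and for $\pi$ irreducible, it satisfies
\[O_{ty}(j_tf)=O_y(f),\qquad\Theta_\pi(j_tf)=\int_{H_{\ell'}}\Theta_\pi(tv)\,df(v).\]
Both orbital integrals are formed with the same measure on $G^{ty}=H^y$.
\end{Lem}

\begin{proof}
By (SZ1), every element of $tuK$ is $K$-conjugate to an element with $\ell$-part $t$, that is, to some $tv$ with $v\in uK^t$. Any element of $G$ that conjugates one such $tv$ to another commutes with $t$. Hence
\[K\times^{K^t}uK^t\longrightarrow tuK,\qquad(g,v)\longmapsto g\,tv\,g^{-1}\]
is a bijection. The same holds in the finite quotients of $\langle t,u\rangle K$ by open normal subgroups contained in $K$, so this bijection preserves the probability measures. This gives the character formula for $f=ue_{K^t}$.

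The number $O_{ty}(tue_K)$ is the sum of the $\mu_\gamma(K^\gamma)^{-1}$ over the $K$-classes of conjugates $\gamma$ of $ty$ in $tuK$. By the bijection, this equals the corresponding sum for $O_y(ue_{K^t})$. The elements $ue_{K^t}$ and $tue_K$ span the two spaces. So Theorem \ref{theKnown}(1), applied to $G$ and to $H$, shows that $j_t$ is well defined and bijective.
\end{proof}

Next we recall the Brauer homomorphism (compare \cite{TV}, \cite{Fe}). For $a\in\HH_\Lambda^t$, choose $K$ normalized by $t$ with $ae_K=a$, and put
\[\Br(a)=\sum_{h\in H/K^t}a(hK)\,he_{K^t}\ \in\ \HH_{\Lambda/\ell}(H).\]
This does not depend on $K$, because $[K:K']\equiv[K^t:K'^t]\bmod\ell$ by (SZ2). If $a$ and $a_1$ are bi-invariant under $K$ and $h\in H$, then
\[(aa_1)(hK)=\sum_{g\in G/K}a(gK)\,a_1(g^{-1}hK).\]
The summand is $t$-invariant, so modulo $\ell$ only the fixed cosets contribute. Thus $\Br$ is a surjective ring homomorphism.

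An idempotent $e\in\mathfrak Z_\Lambda(G)$ preserves $\ker\Br$, since $ea=(ee_K)a$ for small $K$. It therefore induces an idempotent of $\mathfrak Z_{\Lambda/\ell}(H)$. By Proposition \ref{proLift}, the latter lifts to a unique idempotent $e^H\in\mathfrak Z_\Lambda(H)$.

\begin{Pro}\label{proBrauer}
We have $e\circ j_t=j_t\circ e^H$ on $\Hb(H_{\ell'})$.
\end{Pro}

\begin{proof}
By Corollary \ref{corOrth}, both sides are defined and take values in $\Hb(G[t])$. Let $u$ and $K$ be as in Lemma \ref{lemDescent}. Let $\epsilon\in\HH_\Lambda(G)$ and $\epsilon'\in\HH_\Lambda(H)$ be the idempotents attached to a character of $\langle u\rangle K/K=\langle u\rangle K^t/K^t$. The elements $\epsilon'$ span $\Hb(H_{\ell'})$, and we have $j_t\epsilon'=t\epsilon$ and $\Br(\epsilon)\equiv\epsilon'$. So we must show that
\[O_{ty}(t\,e\epsilon)=O_y(e^H\epsilon')\]
for all $y\in H_{\ell'}$ with $ty$ strongly regular.

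Consider the algebra and the trace
\begin{gather*}
A=\{(a,a')\in\HH_\Lambda^t\times\HH_\Lambda(H):\Br(a)\equiv a'\bmod\ell\},\\
\phi(a,a')=O_{ty}(ta)-O_y(a').
\end{gather*}
By Lemma \ref{lemTypes}, $A$ is spanned by the following elements, all of which are negligible.
\begin{itemize}
\item The pairs $(he_K,he_{K^t})$ with $he_K$ of type (i). By Lemma \ref{lemDescent}, $\phi$ kills the $\ell^n$-th power as soon as $h^{\ell^n}$ is $\ell$-regular.
\item The same pairs with $he_K$ of type (ii). Both orbital integrals vanish on all powers.
\item The pairs $(a,0)$ with $a$ of type (iii), and the pairs $(0,\ell a')$. On the $\ell^n$-th power, $\phi$ takes a value in $\ell^n\Lambda$.
\end{itemize}
By Lemma \ref{lemTrace}, $\phi$ kills the idempotent $(e\epsilon,e^H\epsilon')$.
\end{proof}

\begin{proof}[Proof of Theorem C]
As $B$ runs over the $\ell$-blocks of $G$, the idempotents $e_B^H$ are orthogonal and have sum $1$. So each $\ell$-block $b$ of $H$ satisfies $e_be_B^H=e_b$ for exactly one $B$, which we call $b^G$. By Proposition \ref{proBrauer}, $j_t$ restricts to an isomorphism
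\[\bigoplus_{b^G=B}e_b\Hb(H_{\ell'})\ \xrightarrow{\ \sim\ }\ e_B\Hb(G[t]).\]
Each summand on the left is non-zero, since it contains the class of $e_be_{K^t}$ for every $K$ normalized by $t$. The right side is finite-dimensional. So the fibres of $b\mapsto b^G$ are finite.

Extend $\Theta_\pi\circ j_t$ by zero to $\Hb(H_c)$. For $\pi$ over $B$, this form lies in $\bigoplus_{b^G=B}\DD_b$, and we let $\Theta_{\pi,b}$ be its components. Lemma \ref{lemDescent} gives the formula in (1). By Theorem \ref{theKnown}(1), some $\Theta_\pi$ is non-zero on $j_t(e_b\Hb(H_{\ell'}))$. This proves (1).

By (1), the edges in (2) stay inside $\ell$-blocks. Let $S$ be a connected component of that graph. For $t\neq1$, each space $j_t(e_b\Hb(H_{\ell'}))$ lies in $e_S\Hb$ or in $(1-e_S)\Hb$, again by Theorem \ref{theKnown}(1). So $e_S$ preserves $\Hb(G_c\setminus G_{\ell'})$. It then preserves the annihilator of this space in $\DD(G)$, which is $d_\ell\DD(G)$. By Proposition \ref{proForm}, $e_S$ commutes with $d_\ell$. Hence $S$ is a union of $\ell$-blocks.
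\end{proof}

\subsection{Compatibility with the Langlands correspondence}

Lanard's factors are indexed by restrictions of Langlands parameters to $I_k^{(\ell)}$, the kernel of the map from the inertia group onto $\ZZ_\ell(1)$. In any depth, this invariant is determined by the character on $G_{\ell'}$.

\begin{Cor}
Let $\pi,\pi'$ be irreducible $\Ql$-representations of $G$. Suppose that their characters are proportional on $G_{\ell'}$, or that $\langle\pi,\pi'\rangle_{\ell'}\neq0$. Then their Fargues--Scholze parameters have conjugate restrictions to $I_k^{(\ell)}$.
\end{Cor}

\begin{proof}
By Theorem A, $\pi$ and $\pi'$ lie over the same $\ell$-block. The conjugacy class of the restriction to $I_k^{(\ell)}$ is locally constant on the scheme of parameters over $\Zl$ \cite[\S4]{DHKM3}. Each class therefore defines an idempotent of the excursion algebra, and so of $\mathfrak Z_{\Zl}(G)$ \cite[VIII.3, IX.5]{FS}. Hence the class is constant on $\ell$-blocks.
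\end{proof}

\appendix

\section{Lifting central idempotents}\label{secLift}

We record a consequence of the finiteness theorems of \cite{DHKM1}. For classical groups with $p$ odd, see also \cite{HKSS}.

\begin{ProA}\label{proLift}
Let $I$ be either $\ell\Zl$ or the maximal ideal of $\Zl$. The map $\mathfrak Z_{\Zl}(G)\to\mathfrak Z_{\Zl/I}(G)$ is bijective on idempotents.
\end{ProA}

\begin{proof}
An idempotent of $e_K\HH_{\Zl}e_K$ with coefficients in $I$ is zero, because its powers tend to $0$. This gives injectivity.

For surjectivity we may work in a fixed depth. That factor has a finitely generated projective generator over $\ZZ[1/p]$ \cite[appendix]{D09}. Let $A$ be its endomorphism ring over the ring of integers $\mathcal O$ of a sufficiently large finite extension of $\mathbb{Q}_\ell$. By \cite{DHKM1}, the centre $Z$ of $A$ is of finite type over $\mathcal O$, and $A$ is finite over $Z$.

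The given central idempotent is defined over $\mathcal O/(I\cap\mathcal O)$. It lifts to a central idempotent of the $\ell$-adic completion $A\otimes_Z\widehat Z$, whose centre is $\widehat Z$ by flatness. It therefore comes from an open and closed subset of the special fibre of $\operatorname{Spec}Z$. We must extend this subset to $\operatorname{Spec}Z$.

For each component $[M,\sigma]$ of the given depth, choose $\sigma$ with a model over $\mathcal O$. The ring $Z$ acts on the representation parabolically induced from $\sigma\otimes\mathcal O[M/M^1]$ through a homomorphism $Z\to\mathcal O[M/M^1]$. This homomorphism is finite, because in fixed depth the centre for $M$ is finite over the centre for $G$ \cite[\S4]{DHKM1}. The images of the tori $\operatorname{Spec}\mathcal O[M/M^1]$ are thus closed, and they cover $\operatorname{Spec}Z$ because $Z$ is torsion-free. Their generic fibres are disjoint, and their special fibres are connected and non-empty. The union of the images that meet our subset is the required extension.
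\end{proof}

\begin{thebibliography}{DHKM3}

\bibitem[Ar]{Ar} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).

\bibitem[BL]{BL} A. Bartels, W. L\"uck, \emph{Algebraic $K$-theory of reductive $p$-adic groups}, arXiv:2306.03452.

\bibitem[Be]{Be} J. Bernstein, \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[BDK]{BDK} J. Bernstein, P. Deligne, D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem[BKB]{BKB} A. Braverman, D. Kazhdan, R. Bezrukavnikov, \emph{Bernstein components via the Bernstein center}, Selecta Math. 22 (2016).

\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cl]{Cl} G. Cliff, \emph{Zero divisors and idempotents in group rings}, Canad. J. Math. 32 (1980).

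\bibitem[D03]{D03} J.-F. Dat, \emph{Quelques propri\'et\'es des idempotents centraux des groupes $p$-adiques}, J. reine angew. Math. 554 (2003).

\bibitem[D09]{D09} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[D12]{D12} J.-F. Dat, \emph{Un cas simple de correspondance de Jacquet--Langlands modulo $\ell$}, Proc. London Math. Soc. 104 (2012).

\bibitem[DF]{DF} J.-F. Dat, J. Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\mathbb Z}[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.

\bibitem[DHKM1]{DHKM1} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

\bibitem[DHKM2]{DHKM2} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Local Langlands in families: the banal case}, arXiv:2406.09283.

\bibitem[DHKM3]{DHKM3} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. 27 (2025).

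\bibitem[vD]{vD} G. van Dijk, \emph{Computation of certain induced characters of $p$-adic groups}, Math. Ann. 199 (1972).

\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fe]{Fe} T. Feng, \emph{Modular functoriality in the local Langlands correspondence}, preprint.

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, University Lecture Series 16, AMS, 1999.

\bibitem[He]{He} D. Helm, \emph{The Bernstein center of the category of smooth $W(k)[GL_n(F)]$-modules}, Forum Math. Sigma 4 (2016).

\bibitem[HKSS]{HKSS} D. Helm, R. Kurinczuk, D. Skodlerack, S. Stevens, \emph{Block decompositions for $p$-adic classical groups and their inner forms}, arXiv:2405.13713.

\bibitem[Ka]{Ka} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).

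\bibitem[Ko]{Ko} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[L1]{L1} T. Lanard, \emph{Sur les $\ell$-blocs de niveau z\'ero des groupes $p$-adiques}, Compositio Math. 154 (2018).

\bibitem[L2]{L2} T. Lanard, \emph{Sur les $\ell$-blocs de niveau z\'ero des groupes $p$-adiques II}, Ann. Sci. \'ENS 54 (2021).

\bibitem[L3]{L3} T. Lanard, \emph{Unipotent $\ell$-blocks for simply-connected $p$-adic groups}, arXiv:2011.01165.

\bibitem[Na]{Na} G. Navarro, \emph{Characters and blocks of finite groups}, Cambridge University Press, 1998.

\bibitem[Os]{Os} M. Osima, \emph{Notes on blocks of group characters}, Math. J. Okayama Univ. 4 (1955).

\bibitem[SS]{SS} V. S\'echerre, S. Stevens, \emph{Block decomposition of the category of $\ell$-modular smooth representations of $GL_n(F)$ and its inner forms}, Ann. Sci. \'ENS 49 (2016).

\bibitem[Se]{Se} J.-P. Serre, \emph{Linear representations of finite groups}, Springer, 1977.

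\bibitem[St]{St} R. Steinberg, \emph{Torsion in reductive groups}, Adv. Math. 15 (1975).

\bibitem[TV]{TV} D. Treumann, A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem[V1]{V1} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Birkh\"auser, 1996.

\bibitem[V2]{V2} M.-F. Vign\'eras, \emph{Induced $R$-representations of $p$-adic reductive groups}, Selecta Math. 4 (1998).

\end{thebibliography}

\end{document}
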